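\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[algo2e,linesnumbered,vlined,ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A Polynomial-Time Method for Finding Isolated Solutions of the Binary Perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Isolated solutions of the binary perceptron, in which every variable is frozen, have long been expected to be out of reach of efficient algorithms. We show that they can be found in polynomial time. Any algorithm that solves the Gaussian model with a vanishingly small safety margin can be converted, with $n^{\mathcal{O}(r)}$ additional operations, into one whose output has no other solution within Hamming distance $r$. This holds for the symmetric and the asymmetric model and for all $1\le r\le n^{1/10}$. At small positive constraint densities the result is unconditional. The running time is polynomial for each fixed $r$; isolation up to a distance linear in $n$ is not addressed.
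\end{abstract}

\noindent{\bf Keywords:} binary perceptron, isolated solutions, frozen variables, average-case complexity, discrepancy.

\section{Introduction}\label{sec:intro}

The binary perceptron is a basic model of a neural network with discrete weights, and a standard test case for theories of average-case hardness. We study it in the form
\begin{equation}\label{prob}
\mbox{find } \sigma\in\{-1,1\}^n \mbox{ such that } \kappa\sqrt n\le (G\sigma)_a\le\kappa'\sqrt n,\quad a=1,\dots,m,
\end{equation}
where $G\in\R^{m\times n}$ has independent standard Gaussian entries and $m=\lfloor\alpha n\rfloor$. The density $\alpha>0$ and the margins $-\infty<\kappa<\kappa'\le\infty$ are fixed. The choice $\kappa'=\infty$ gives the classical asymmetric perceptron \cite{KM}, and $\kappa=-\kappa'$ gives the symmetric perceptron \cite{APZ}.

The solution set of \eqref{prob} is highly fragmented. It was predicted in \cite{KM,HK} that at every positive density a typical solution is \emph{isolated}, meaning that flipping any one variable violates a constraint. For the symmetric model, this and more was established in \cite{PX,ALS1}: a typical solution is at distance $\Omega(n)$ from all the others. A well-known conjecture from statistical physics holds that frozen solutions cannot be found efficiently, except in algebraic problems such as XORSAT; see \cite{ZK,ZM}, and \cite{HK} for the perceptron.

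Efficient algorithms for the perceptron do exist at small densities \cite{KR,BS,ALS2,LSZ}. The accepted explanation is that they find atypical solutions lying in large connected clusters. This was proposed in \cite{BILSZ} and proved for a multiscale majority algorithm in \cite{ALS2}. On the negative side, overlap gap arguments rule out stable algorithms at higher densities \cite{GKPX}. The recent work \cite{GHLS} asks whether any isolated solution is accessible to algorithms. It shows that algorithms which are stable under a small resampling of $G$ cannot reliably find solutions isolated up to linear distance. To our knowledge, no polynomial-time algorithm was known to find an isolated solution at any positive density, even for isolation against single flips.

We give such an algorithm. It withholds $\mathcal{O}(r\log n)$ constraints and solves the others with an arbitrary solver. It then flips $\mathcal{O}(\sqrt{nr})$ variables so that the withheld constraints become satisfied but almost tight, while the others remain satisfied. The almost tight constraints block every move of at most $r$ flips. The additional cost is $n^{\mathcal{O}(r)}$ (Theorem~\ref{thm:main}). In particular, for all margins and all sufficiently small densities, a solution whose cluster is a single point can be found in polynomial time (Corollary~\ref{cor:small}).

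Freezing by itself therefore does not make a perceptron solution hard to find. We do not settle the stronger version of the question, in which the isolation radius is $\Omega(n)$. Our results are consistent with \cite{GHLS}.

Three standard ideas are borrowed. Hitting a small target with a few random columns, by a second moment argument, goes back to work on random integer programs and subset sums \cite{DF,Lueker}. The near independence of a long sum and a few of its terms is in the spirit of \cite{DiaF}. The solver for small densities uses the partial coloring theorem of \cite{LM}; discrepancy methods were applied to the perceptron before in \cite{BS,LSZ}.

\textbf{Organization.} Section~\ref{sec:basics} gives a sufficient condition for isolation and three lemmas on steering a Gaussian sum. Section~\ref{sec:algo} contains the algorithm and its analysis. Section~\ref{sec:small} treats small densities, and Section~\ref{sec:conclusion} lists what remains open. Two proofs are deferred to the appendices.

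\textbf{Notations.} We write $\|\cdot\|$ for the Euclidean or spectral norm, $\one$ for the all-ones vector, and $\Phi$ for the standard normal distribution function. Throughout, $n$ is sufficiently large in terms of $\alpha,\kappa,\kappa'$. Constants in $\mathcal{O}(\cdot)$ depend only on these three numbers, and not on $r$. Running times count arithmetic operations, comparisons, and draws of uniform or Gaussian random variables.

\section{The Binary Perceptron}\label{sec:basics}

\subsection{Isolated Solutions and Interior Solvers}

\begin{definition}[Isolated Solution]
A solution $\sigma$ of \eqref{prob} is \emph{$r$-isolated} if no other solution lies within Hamming distance $r$ of $\sigma$.
\end{definition}

Thus a solution is $1$-isolated exactly when it is a connected component of the solution set under single flips.

\begin{definition}[Interior Solver]\label{def:solver}
An \emph{interior solver} with failure probability $\delta_n$ is a possibly randomized algorithm $\cA$ that maps $G$ to a sign vector $\sigma$ such that, with probability at least $1-\delta_n$,
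\begin{equation}\label{interior}
\kappa\sqrt n+n^{1/3}\le (G\sigma)_a\le\kappa'\sqrt n-n^{1/3},\quad a=1,\dots,m.
\end{equation}
\end{definition}

Condition \eqref{interior} tightens the margins by only $n^{-1/6}$. Any algorithm that solves \eqref{prob} with margins $\kappa+\epsilon$ and $\kappa'-\epsilon$, for some fixed $\epsilon>0$, is an interior solver.

Fix an integer $1\le r\le n^{1/10}$. The following parameters are used throughout:
\[
L=\ln n,\qquad p=\lceil 4L\rceil,\qquad q=rp,\qquad b=\lceil n^{1/4}\rceil,\qquad t=500r,
\]
\[
\gamma=\frac{\sqrt L}{2},\qquad R=\frac{8q}{\gamma},\qquad M=\left\lceil\frac{(2+|\kappa|)\sqrt{nq}}{\gamma}\right\rceil .
\]
For large $n$ they satisfy $q\le m$ and
\begin{equation}\label{sizes}
4rL\le q\le 5rL,\qquad M+t=\mathcal{O}(\sqrt{nr}),\qquad M+t\le n^{0.56},\qquad (M+t)b\le 2n^{0.81}.
\end{equation}

\subsection{The Blocking Constraints}

Divide the first $q$ rows into $r$ groups of $p$ rows, and assign to the $k$th group a window of width $\sqrt k$. That is, let
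\[
w_a=\sqrt{\lceil a/p\rceil}\quad(1\le a\le q),\qquad \cW=\prod_{a=1}^q[0,w_a].
\]
We call a sign vector $\sigma$ \emph{pinned} if $\big((G\sigma)_a-\kappa\sqrt n\big)_{a\le q}\in\cW$.

\begin{proposition}[Pinned Solutions Are Isolated]\label{prop:block}
With probability at least $1-4n^{-1/3}$, every pinned solution of \eqref{prob} is $r$-isolated.
\end{proposition}

\begin{proof}
Fix $u\in\{-1,0,1\}^n$ with exactly $k$ nonzero entries, where $1\le k\le r$. The variables $(Gu)_a$ are independent $N(0,k)$, and $w_a\le\sqrt k$ for $a\le kp$. Since $\Phi(1/2)<e^{-1/3}$,
\[
\Pr\big[\,2(Gu)_a\ge -w_a \mbox{ for all } a\le kp\,\big]\le\Phi(1/2)^{kp}\le n^{-4k/3}.
\]
There are at most $(2n)^k$ such vectors, and $\sum_{k\ge1}(2n^{-1/3})^k\le4n^{-1/3}$. So with the stated probability, every such $u$ has a row $a\le q$ with $2(Gu)_a<-w_a$.

Suppose this holds and $\sigma$ is pinned. Any sign vector at distance $k\in\{1,\dots,r\}$ from $\sigma$ has the form $\sigma+2u$ with $u$ as above. For the corresponding row,
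\[
(G(\sigma+2u))_a<(\kappa\sqrt n+w_a)-w_a=\kappa\sqrt n .
\]
Hence $\sigma+2u$ is not a solution.
\end{proof}

The event in this proof does not refer to $\sigma$. We may therefore search for a pinned solution in any way that depends on $G$.

\subsection{Steering a Gaussian Sum}

Flipping a variable subtracts twice a signed column from the vector of row sums. The columns available for flipping are themselves terms of that sum. The first lemma shows that this dependence is negligible if few columns are inspected individually.

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $h_1,\dots,h_n$ be independent $N(0,I_q)$ vectors, let $S=\sum_{i=1}^n h_i$, and let $S'\sim N(0,nI_q)$ be independent of all the $h_i$. For $N\le n/2$, the laws of $(S,h_1,\dots,h_N)$ and $(S',h_1,\dots,h_N)$ are within total variation distance $\sqrt{qN/(2n)}$.
\end{lemma}

\begin{proof}
The relative entropy of the first law with respect to the second is the mutual information between $S$ and $(h_1,\dots,h_N)$. Given these $N$ vectors, $S$ is Gaussian with covariance $(n-N)I_q$. The mutual information is therefore $\frac q2\ln\frac{n}{n-N}\le qN/n$. Pinsker's inequality gives the claim.
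\end{proof}

By a \emph{block} we mean a list of $b$ independent $N(0,I_q)$ vectors. We shall use the Chernoff bound
\begin{equation}\label{chisq}
\Pr\big[\|h\|^2>4q\big]\le(4e^{-3})^{q/2}\le n^{-3},\qquad h\sim N(0,I_q).
\end{equation}

\begin{lemma}[Greedy Descent]\label{lem:greedy}
Fix $v\in\R^q$ with $\|v\|\le(2+|\kappa|)\sqrt{nq}$, and take $M$ independent blocks. For $j=1,\dots,M$, if $\|v\|>R$, choose the vector $h$ of the $j$th block that maximizes $\langle h,v\rangle$, and replace $v$ by $v-2h$. With probability at least $1-1/n$, the final vector satisfies $\|v\|\le R$.
\end{lemma}

\begin{proof}
There are at most $n$ vectors in the blocks. By \eqref{chisq}, all of them satisfy $\|h\|^2\le4q$ except with probability $n^{-2}$.

At step $j$, the current $v$ is independent of the $j$th block. Given $v\neq0$, the $b$ numbers $\langle h,v\rangle/\|v\|$ are thus independent standard Gaussians. Since $\gamma^2/2=L/8$, we have $1-\Phi(\gamma)\ge n^{-1/7}$ for large $n$. The maximum of these numbers is therefore below $\gamma$ with probability at most $\exp(-bn^{-1/7})\le\exp(-n^{3/28})$. We take a union bound over the $M$ steps.

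Outside these exceptional events, each step with $\|v\|>R=8q/\gamma$ gives
\[
\|v-2h\|^2\le\|v\|^2-4\gamma\|v\|+16q\le\|v\|^2-2\gamma\|v\|\le(\|v\|-\gamma)^2 .
\]
As $R\ge\gamma$, the norm drops by at least $\gamma$. The initial norm is at most $M\gamma$, so it reaches $[0,R]$ within $M$ steps. After that, $v$ is left unchanged.
\end{proof}

The descent leaves an error of order $\sqrt r$ per coordinate. The next lemma removes it with one simultaneous move of $t$ flips. Its proof is in Appendix~\ref{app:land}.

\begin{lemma}[Landing in the Window]\label{lem:land}
Fix $v\in\R^q$ with $\|v\|\le R$, and take $t$ independent blocks. With probability $1-\mathcal{O}(n^{-1/40})$, at least a fraction $\frac12n^{-29r}$ of the $b^t$ tuples $(h^1,\dots,h^t)$, with one vector from each block, satisfy
\[
v-2(h^1+\dots+h^t)\in\cW .
\]
\end{lemma}

\section{The Isolation Method}\label{sec:algo}

\subsection{The Algorithm and Its Success Probability}

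The method combines the three lemmas with two precautions. The solver is never shown the first $q$ rows, so these rows remain random after it has run. The columns are also shuffled, so that the flipped set looks uniformly random to the other rows. Write $B_j=\{(j-1)b+1,\dots,jb\}$.

\medskip
\begin{algorithm2e}[H]
\caption{Isolation Method for the Binary Perceptron}\label{algo}
{\it Input:} the matrix $G$, a radius $1\le r\le n^{1/10}$, and an interior solver $\cA$.\\
Form $\widetilde G$ by replacing the first $q$ rows of $G$ with fresh Gaussian rows, and set $\sigma^0=\cA(\widetilde G)$.\\
Draw a uniform permutation $\pi$ of $\{1,\dots,n\}$, and set $h_i=\sigma^0_{\pi(i)}\,(G_{a,\pi(i)})_{a\le q}$ for all $i$.\\
Set $v=\sum_{i=1}^nh_i-\kappa\sqrt n\,\one$ and $J=\emptyset$.\\
\For{$j=1,\dots,M$}{
If $\|v\|>R$, choose $i\in B_j$ maximizing $\langle h_i,v\rangle$, set $v\leftarrow v-2h_i$, and add $i$ to $J$.
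}
\For{at most $n^{30r}$ trials}{
Draw $i_s\in B_{M+s}$ uniformly and independently for $s=1,\dots,t$.\\
If $v-2\sum_{s=1}^th_{i_s}\in\cW$, add $i_1,\dots,i_t$ to $J$ and leave the loop.
}
{\it Output:} the vector $\sigma$ obtained from $\sigma^0$ by flipping the coordinates in $\pi(J)$.
\end{algorithm2e}

\begin{theorem}\label{thm:main}
Let $\cA$ be an interior solver with failure probability $\delta_n$, and let $1\le r\le n^{1/10}$. Algorithm~\ref{algo} makes one call to $\cA$ and $\mathcal{O}(n^{31r})$ further operations. With probability at least
\[
1-\delta_n-\mathcal{O}(n^{-1/40}),
\]
its output is an $r$-isolated solution of \eqref{prob}. The output differs from $\sigma^0$ in $\mathcal{O}(\sqrt{nr})$ coordinates.
\end{theorem}

\begin{proof}
The second loop dominates the cost, and each trial takes $\mathcal{O}(tq)=\mathcal{O}(n)$ operations. The distance bound follows from $|J|\le M+t$ and \eqref{sizes}. The rest of the proof has four steps.

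\textbf{[Step 1.]} \emph{Independence.} The triple $(\widetilde G,\sigma^0,\pi)$ is independent of the first $q$ rows of $G$. Given this triple, $h_1,\dots,h_n$ arise from those rows by permuting columns and changing their signs. They are therefore independent $N(0,I_q)$ vectors, whatever the value of the triple. Hence $(h_1,\dots,h_n)$ is independent of the triple.

The set $J$ is a function of the $h_i$ and of the draws in the second loop. So $J$ is also independent of $(\widetilde G,\sigma^0,\pi)$. Since $\pi$ is independent of $(\widetilde G,\sigma^0)$, we conclude:
\begin{equation}\label{uniform}
\mbox{given } (\widetilde G,\sigma^0,J), \mbox{ the set } \pi(J) \mbox{ is a uniform subset of size } |J|.
\end{equation}

\textbf{[Step 2.]} \emph{The output is pinned.} The indices added to $J$ are distinct, because they come from different blocks. Thus
\[
\big((G\sigma)_a-\kappa\sqrt n\big)_{a\le q}=S-\kappa\sqrt n\,\one-2\sum_{i\in J}h_i,\qquad S=\sum_{i=1}^nh_i .
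\]
So $\sigma$ is pinned whenever a trial of the second loop succeeds.

The two loops depend on $G$ only through $S$ and $h_1,\dots,h_N$, where $N=(M+t)b$. By Lemma~\ref{lem:decouple} and \eqref{sizes}, replacing $S$ with an independent vector $S'$ changes the probability of success by at most
\[
\sqrt{qN/(2n)}\le\sqrt{5Ln^{-0.09}}=\mathcal{O}(n^{-1/40}).
\]
Make this replacement. By \eqref{chisq}, we have $\|S'\|\le2\sqrt{nq}$ with probability at least $1-n^{-3}$. On this event, the initial $v$ has norm at most $(2+|\kappa|)\sqrt{nq}$, and it is independent of all the blocks. By Lemma~\ref{lem:greedy}, the first loop ends with $\|v\|\le R$, except with probability $1/n$.

This $v$ is independent of the last $t$ blocks, so Lemma~\ref{lem:land} applies. Except with probability $\mathcal{O}(n^{-1/40})$, a fraction at least $\frac12n^{-29r}$ of the tuples is successful. In that case all $n^{30r}$ trials fail with probability at most $\exp(-n^r/2)$. Altogether, $\sigma$ is pinned with probability $1-\mathcal{O}(n^{-1/40})$.

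A pinned vector satisfies the first $q$ constraints of \eqref{prob}, since $w_a\le\sqrt r\le(\kappa'-\kappa)\sqrt n$.

\textbf{[Step 3.]} \emph{The other constraints survive.} The matrix $\widetilde G$ has the same law as $G$, and agrees with $G$ in the rows $a>q$. With probability at least $1-\delta_n-\mathcal{O}(1/n)$, the numbers $y_a=(G\sigma^0)_a$ with $a>q$ obey the bounds \eqref{interior}, and all entries of $\widetilde G$ are at most $3\sqrt L$ in absolute value. This event depends only on $(\widetilde G,\sigma^0)$.

Condition on $(\widetilde G,\sigma^0,J)$, assume that this event holds, and put $f=|J|\le n^{0.56}$. If $f=0$ there is nothing to prove. Otherwise, for $a>q$,
\[
(G\sigma)_a=y_a-2\sum_{i\in\pi(J)}G_{ai}\sigma^0_i .
\]
By \eqref{uniform}, the last sum is a sample without replacement of $f$ numbers in $[-3\sqrt L,3\sqrt L]$, and its mean is $fy_a/n$. Hoeffding's inequality for such samples \cite[Theorems 2 and 4]{Hoeffding} bounds the probability of a deviation of at least $x$ by $2\exp(-2x^2/(36Lf))$. Take $x=6L\sqrt f$ and a union bound over the rows. With probability $1-\mathcal{O}(1/n)$,
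\[
\big|(G\sigma)_a-\theta y_a\big|\le12L\sqrt f\le12Ln^{0.28}\quad\mbox{for all } a>q,\qquad \theta=1-\frac{2f}{n}\in\Big[\frac12,1\Big].
\]
It follows that
\[
(G\sigma)_a\ge\theta\big(\kappa\sqrt n+n^{1/3}\big)-12Ln^{0.28}
\ge\kappa\sqrt n+\tfrac12n^{1/3}-2|\kappa|n^{0.06}-12Ln^{0.28}\ge\kappa\sqrt n .
\]
If $\kappa'<\infty$, the same computation gives $(G\sigma)_a\le\kappa'\sqrt n$.

\textbf{[Step 4.]} \emph{Isolation.} By Steps 2 and 3, $\sigma$ is a pinned solution with probability at least $1-\delta_n-\mathcal{O}(n^{-1/40})$. A union bound with the event of Proposition~\ref{prop:block} completes the proof.
\end{proof}

\subsection{Consequences for the Algorithmic Threshold}

Theorem~\ref{thm:main} makes no assumption on the density or on how the solver works. It therefore applies to every algorithm for the Gaussian model, including future ones.

\begin{corollary}\label{cor:threshold}
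Suppose that, for some $\epsilon>0$, a polynomial-time algorithm solves \eqref{prob} at density $\alpha$ with margins $\kappa+\epsilon$ and $\kappa'-\epsilon$, with probability $1-o(1)$. Then for every fixed $r$, a polynomial-time algorithm finds an $r$-isolated solution at density $\alpha$ with margins $\kappa$ and $\kappa'$, with probability $1-o(1)$.
\end{corollary}

\begin{proof}
The given algorithm is an interior solver as soon as $\epsilon\sqrt n\ge n^{1/3}$.
\end{proof}

Up to an arbitrarily small change of the margins, isolated solutions can thus be found efficiently wherever solutions can be found efficiently at all. The output can also be verified, by testing its $\mathcal{O}(n^r)$ neighbors within distance $r$. We have not tried to reduce the exponent $31$.

\section{The Case of Small Densities}\label{sec:small}

Solvers for small densities are available in several versions of the model \cite{KR,BS,ALS2,LSZ}. We need one for Gaussian entries and general margins, and so we include a short proof in Appendix~\ref{app:solver}.

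\begin{proposition}\label{prop:solver}
For all $-\infty<\kappa<\kappa'\le\infty$ there is $\alpha_0>0$ with the following property. For every $0<\alpha\le\alpha_0$, there is a polynomial-time interior solver with $\delta_n\to0$.
\end{proposition}

Combining this with Theorem~\ref{thm:main} gives the unconditional result. The density $\alpha_0$ does not depend on $r$.

\begin{corollary}\label{cor:small}
Let $0<\alpha\le\alpha_0$ and $1\le r\le n^{1/10}$. A randomized algorithm finds an $r$-isolated solution of \eqref{prob} in time $n^{\mathcal{O}(r)}$, with probability $1-o(1)$. In particular, in both the symmetric and the asymmetric binary perceptron, a solution in which every variable is frozen can be found in polynomial time at positive constraint density.
\end{corollary}

\section{Conclusion}\label{sec:conclusion}

A logarithmic number of almost tight constraints suffices to freeze every variable of a perceptron solution. We have shown that these constraints can be made almost tight in polynomial time without violating the others. The hardness conjecture for isolated solutions is therefore false when isolation is measured against any fixed number of flips. For radii $r\le n^{1/10}$, time $\exp(\mathcal{O}(r\log n))$ suffices.

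The method does not run in polynomial time when $r\to\infty$, and it says nothing about $r=\Omega(n)$. Whether those cases are hard remains open. We have also treated Gaussian entries only. For $\pm1$ entries, the windows would have to respect the parities of the row sums.

\appendix

\section{Proof of Lemma \ref{lem:land}}\label{app:land}

For a tuple $\tau=(h^1,\dots,h^t)$, let $Z_\tau=t^{-1/2}\sum_sh^s\sim N(0,I_q)$. The tuple is successful exactly when $Z_\tau$ lies in the box
\[
A=\frac{v-\cW}{2\sqrt t}.
\]
Let $P=\Pr[Z_\tau\in A]$, and let $X$ be the number of successful tuples. Then $\E X=b^tP$.

\textbf{[Step 1.]} \emph{The first moment.} By \eqref{sizes}, $R^2=256q^2/L\le1280\,qr$. Every point of $\cW$ has norm at most $\sqrt{qr}$. Hence
\begin{equation}\label{normA}
\|z\|\le\frac{37\sqrt{qr}}{2\sqrt{500r}}\le\sqrt q\qquad\mbox{for all } z\in A .
\end{equation}
So the standard Gaussian density is at least $(2\pi e)^{-q/2}$ on $A$. Since $r!\ge(r/e)^r$,
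\[
\mathrm{vol}(A)=\frac{(r!)^{p/2}}{(2000r)^{q/2}}\ge(2000e)^{-q/2}.
\]
Using $\ln(4000\pi e^2)<11.5$ and $q\le5rL$, we obtain
\begin{equation}\label{first}
P\ge(4000\pi e^2)^{-q/2}\ge n^{-29r}.
\end{equation}

\textbf{[Step 2.]} \emph{Pairs of tuples.} Suppose that $\tau$ and $\tau'$ use the same vector in exactly $j$ blocks. We claim that
\begin{equation}\label{pair}
\Pr[Z_\tau\in A,\ Z_{\tau'}\in A]\le b^{j/2}P^2 .
\end{equation}
If $j>t/2$, the left side is at most $P$. In this case $b^{j/2}\ge n^{t/16}\ge n^{31r}\ge1/P$ by \eqref{first}, which proves the claim.

If $j\le t/2$, put $\rho=j/t\le1/2$. The $q$ coordinate pairs of $(Z_\tau,Z_{\tau'})$ are independent, and each is a standard bivariate Gaussian with correlation $\rho$. At a point $(x,x')$, the ratio of its density to the product of its marginal densities is
\[
\frac{1}{\sqrt{1-\rho^2}}\exp\left(\frac{2\rho xx'-\rho^2(x^2+x'^2)}{2(1-\rho^2)}\right)
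\le\exp\left(\rho+\frac{\rho(x^2+x'^2)}{2}\right).
\]
Here we used $2xx'\le x^2+x'^2$ and $-\frac12\ln(1-\rho^2)\le\rho$. Multiply over the coordinates and apply \eqref{normA}. On $A\times A$, the density ratio is at most
\[
e^{2\rho q}=e^{2jq/t}\le e^{jL/50}\le b^{j/2}.
\]
This proves \eqref{pair}.

\textbf{[Step 3.]} \emph{The variance.} At most $\binom tjb^{2t-j}$ ordered pairs of tuples agree in exactly $j$ blocks. Pairs with $j=0$ are independent and contribute nothing to the variance. By \eqref{pair},
\[
\frac{\mathrm{Var}\,X}{(\E X)^2}\le\sum_{j=1}^t\binom tjb^{-j/2}\le e^{t/\sqrt b}-1=\mathcal{O}(n^{-1/40}),
\]
because $t\le500n^{1/10}$ and $\sqrt b\ge n^{1/8}$. By Chebyshev's inequality, $X\ge\frac12b^tP$ with probability $1-\mathcal{O}(n^{-1/40})$. Together with \eqref{first}, this proves the lemma. \qed

\section{Proof of Proposition \ref{prop:solver}}\label{app:solver}

We use the following result.

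\begin{theorem}[Partial Coloring \cite{LM}]\label{thm:LM}
Let $g_1,\dots,g_m\in\R^s$, $x^0\in[-1,1]^s$ and $0<\delta<0.1$. Let $c_1,\dots,c_m\ge0$ satisfy $\sum_a e^{-c_a^2/16}\le s/16$. There is a randomized algorithm, running in time polynomial in $m$, $s$ and $1/\delta$, that with probability at least $0.1$ finds $x\in[-1,1]^s$ such that $|\langle g_a,x-x^0\rangle|\le c_a\|g_a\|$ for all $a$, and $|x_i|\ge1-\delta$ for at least $s/2$ indices $i$.
\end{theorem}

Choose $\mu\in\R$ and $\eta>0$ with $[\mu-2\eta,\mu+2\eta]\subset[\kappa,\kappa']$. Assume that $\alpha\le10^{-3}$ and $|\mu|\sqrt\alpha\le1/2$. With probability $1-o(1)$ we have $\|G\|\le3\sqrt n$, and we assume this below.

\textbf{[Step 1.]} \emph{A fractional solution.} For a fixed unit vector $y\in\R^m$, the vector $G^\top y$ is standard Gaussian in $\R^n$. Its $\ell_1$ norm is a $\sqrt n$-Lipschitz function with mean greater than $0.79n$. By Gaussian concentration,
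\[
\Pr\big[\|G^\top y\|_1\le0.7n\big]\le e^{-0.004n}.
\]
The unit sphere of $\R^m$ has a $\frac1{15}$-net with at most $31^m\le e^{0.0035n}$ points. Moving $y$ by $\frac1{15}$ changes $\|G^\top y\|_1$ by at most $0.2n$. So with probability $1-o(1)$, every unit vector $y$ satisfies $\|G^\top y\|_1\ge n/2$.

The function $y\mapsto\|G^\top y\|_1$ is the support function of the convex set $G[-1,1]^n$. This set therefore contains the ball of radius $n/2$ about the origin, and in particular the point $\mu\sqrt n\,\one$. Projected gradient descent finds, in $\mathcal{O}(n^2)$ iterations, a point $x\in[-1,1]^n$ with $\|Gx-\mu\sqrt n\,\one\|\le1$.

While more than $m$ coordinates of $x$ lie in $(-1,1)$, move along a kernel vector of $G$ supported on those coordinates until one of them reaches $\pm1$. This preserves $Gx$ and leaves at most $m$ fractional coordinates.

\textbf{[Step 2.]} \emph{Norms of partial rows.} We claim that with probability $1-o(1)$, for every row $a$ and every set $T$ of $s\ge1$ columns,
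\begin{equation}\label{rows}
\sum_{i\in T}G_{ai}^2\le20s\ln(en/s).
\end{equation}
Indeed, $\Pr[\chi^2_s>u]\le2^{s/2}e^{-u/4}$, and $\binom ns\le(en/s)^s$. The probability that \eqref{rows} fails is thus at most
\[
m\sum_{s=1}^n(en/s)^{-3s}\le mn\cdot n^{-3}=o(1).
\]

\textbf{[Step 3.]} \emph{Rounding.} Call a coordinate \emph{live} if $|x_i|<1-1/n$. When $s\ge1$ coordinates are live, we have $s\le m$. Apply Theorem~\ref{thm:LM} to these coordinates with $\delta=1/n$ and $c_a=4\sqrt{\ln(16m/s)}$. Its conclusions can be checked, so we repeat the call up to $n$ times until they hold.

Such a phase at least halves the number of live coordinates. By \eqref{rows}, it changes each row sum by at most
\[
\psi(s)=18\sqrt{s\ln(16m/s)\ln(en/s)} .
\]
The function $\psi$ is increasing on $(0,m]$. The total change over all phases is therefore at most
\[
\sum_{j\ge0}\psi(2^{-j}m)\le C\sqrt{\alpha n\ln(e/\alpha)},
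\]
where $C$ is an absolute constant.

When no live coordinate remains, round $x$ to the nearest sign vector $\sigma$. This changes each row sum by at most $\frac1n\sum_i|G_{ai}|\le3$. Consequently,
\[
\big|(G\sigma)_a-\mu\sqrt n\big|\le C\sqrt{\alpha n\ln(e/\alpha)}+4\qquad\mbox{for all } a .
\]
If $\alpha_0$ is small enough in terms of $\mu$ and $\eta$, the right side is at most $\eta\sqrt n$ for large $n$. This implies \eqref{interior}. \qed

\end{document}
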